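# Homology spheres that bound only very indefinite 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ we construct an integral homology 3-sphere such that every compact smooth oriented 4-manifold it bounds has $b^+\ge k$ and $b^-\ge k$. We also show that every filling of the connected sum of $n$ Poincaré spheres has $b^-\ge 7n/30$. No hypothesis is placed on the first homology of the filling. The proof uses $SU(p)$ instantons for a prime $p$ tending to infinity.

## 1. Introduction

All manifolds are smooth and oriented. For a closed 3-manifold $Y$, put
$$\mathfrak b^\pm(Y)=\min\{b^\pm(X): X\text{ compact},\ \partial X=Y\}.$$
For rational homology spheres these are rational homology cobordism invariants. Both are positive exactly when $Y$ bounds no definite 4-manifold.

**Previous results.** Examples with $\mathfrak b^+,\mathfrak b^-\ge1$ are due to Nozaki–Sato–Taniguchi [NST], Golla–Larson [GL], and Daemi–Lidman–Miller Eismeier [DLiM]. Their obstructions concern only definite fillings.

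Using Frøyshov's invariant $q_3$ [Fr], Daemi–Liu–Miller Eismeier [DLM] recently proved that
$$-b^+(X)\le q_3(Y)\le b^-(X)$$
when $Y=\partial X$ is a homology sphere and $H_1(X)$ has **no 2-torsion**. They computed $q_3(\#^nP)=n$, where $P$ is the Poincaré sphere, oriented as the boundary of the negative $E_8$ plumbing. They deduced that $\#^nP$ has Dehn surgery number $n$.

Because of the torsion hypothesis, this inequality does not bound $\mathfrak b^\pm$. It also constrains only one sign for a given $Y$. To our knowledge, no rational homology sphere was known to have $\mathfrak b^+\ge2$ or $\mathfrak b^-\ge 2$.

**New results.**

**Theorem A.** *For every $k$ there is an integral homology sphere $Y$ such that every compact 4-manifold $X$ with $\partial X=Y$ satisfies $b^+(X)\ge k$ and $b^-(X)\ge k$.*

By Myers [My], $Y$ can be taken hyperbolic.

Theorem A follows from explicit inequalities. Let $\Sigma_r$ be $r$-surgery on the right-handed trefoil. Then $-\Sigma_1=P$, $-\Sigma_2$ and $-\Sigma_3$ are the links of $\mathbb C^2/\Gamma$ for the binary icosahedral, octahedral and tetrahedral groups, of orders $120$, $48$ and $24$. Write $nY$ for a disjoint union of $n$ copies of $Y$.

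**Theorem B.** *Let $X$ be any compact 4-manifold.*

1. *If $\partial X=n\Sigma_1$, then $b^+(X)\ge 7n/30$.*
2. *If $\partial X=n\Sigma_3$, then $b^+(X)\ge 7n/72$.*
3. *If $\partial X=n\Sigma_1\sqcup m(-\Sigma_2)$, then $b^+(X)\ge n/30$, for every $m$.*

Attaching 3-handles gives the same bounds for connected sums. We do not claim that the constants are sharp.

**Corollary C.**

1. *If Dehn surgery on an $l$-component link in $S^3$ is rational homology cobordant to $\#^nP$, then $l\ge7n/30$.*
2. *A closed 4-manifold containing $n$ disjoint negative definite $E_8$ plumbings has $b^+\ge7n/30$.*

**Method.** Choose a prime $p$ not dividing the torsion of $H_1(X)$. The clock and shift matrices generate a subgroup $E\cong(\mathbb Z/p)^2$ of $PU(p)$. The $E$-equivariant count of flat $SU(p)$ connections on $X$ is a nonzero class of degree $b^+(X)(p^2-1)$. We extend this class over a Floer complex of the boundary. That complex is built from varieties of square-zero matrices, and this forces the class to vanish if its degree is below about $cnp^2$, where $c$ is the constant in Theorem B. Letting $p\to\infty$ gives the theorem.

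Several ideas are borrowed.

- The Euler class of the adjoint representation plays the role of $w_3$ in [Fr, DLM].
- Removing reducibles with a twisted torus comes from [KM].
- The complex is of the Morse–Bott type used in [AB, Au, ME].
- Comparing icosahedral and octahedral energies comes from [DLiM].

**Analytic input.** We quote the following standard results, for structure group $SU(p)$, in the forms stated in §4.

- Fredholm theory, exponential decay, chain compactness and gluing at nondegenerate flat limits [D2, Chapters 3–5], [MMR].
- Holonomy perturbations and their Uhlenbeck compactness theorem [Kr, §3], [KM, §3].
- Orientations [D1, Kr, KM].
- The ADHM correspondence and its equivariant form [DK, Chapter 3], [KN].

## 2. Theorem B implies the other results

We use two facts about surgery.

First, for $r>s>0$ there is a negative definite cobordism from $\Sigma_s$ to $\Sigma_r$ [OS].

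Second, rational surgery on an $l$-component link in an integral homology sphere is realised by a cobordism with $b^+\le l$, and also by one with $b^-\le l$. To see this, expand each coefficient as a continued fraction whose terms after the first are all $\le-2$, or all $\ge2$.

The second fact and Theorem B(1) give Corollary C(1). Removing the plumbings gives C(2).

*Proof of Theorem A.* Put $n=30(k+1)$ and $m=320(k+1)$. Choose $r_1,\dots,r_m\in(2,3)$ with distinct prime numerators, and let
$$Y'=(\#^n\Sigma_1)\,\#\,(-\Sigma_{r_1})\,\#\cdots\#\,(-\Sigma_{r_m}).$$
Suppose $\partial X=Y'$, and split the boundary into its summands with 3-handles.

Attach the cobordisms from $\Sigma_2$ to $\Sigma_{r_i}$. Theorem B(3) gives $b^+(X)\ge k+1$.

To $-X$, attach instead the cobordisms from $\Sigma_{r_i}$ to $\Sigma_3$, and cap each $-\Sigma_1$ with the trace of $+1$-surgery. Theorem B(2) gives $b^-(X)\ge 7m/72-n\ge k+1$.

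The group $H_1(Y')$ is cyclic. Hence some Dehn surgery on a knot representing a generator is an integral homology sphere $Y$. The second fact, applied to the dual knot, gives $\mathfrak b^\pm(Y)\ge\mathfrak b^\pm(Y')-1\ge k$. ∎

## 3. Two elementary estimates

Let $\mathcal N_w=\{A\in\operatorname{End}(\mathbb C^w):A^2=0\}$.

**Lemma 3.1.** *With coefficients in any field, $H^j_c(\mathcal N_w)=0$ for $j<w^2/4-1$.*

*Proof.* We may assume $w\ge3$. Let $U_l(A)$ be the span of $e_1,Ae_1,\dots,e_l,Ae_l$. This subspace is $A$-invariant, and its dimension grows by at most two at each step. Stop at the first $l$ for which $q=\dim U_l\ge(w-1)/2$. Then $|q-w/2|\le1$.

Stratify $\mathcal N_w$ successively by $\dim U_1,\dim U_2,\dots$, up to the stopping time. By the long exact sequences in $H_c^*$, it suffices to treat one stratum.

On a stratum, send $A$ to the triple consisting of $U_l$ and the induced endomorphisms $A'$ of $U_l$ and $A''$ of $\mathbb C^w/U_l$. The conditions defining the stratum depend only on $(U_l,A')$. So each nonempty fibre is the whole vector space
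$$\{B\in\operatorname{Hom}(\mathbb C^w/U_l,U_l):A'B+BA''=0\}.$$
Checking Jordan blocks of sizes one and two shows that its complex dimension is at least $q(w-q)/2$. Its real dimension is therefore at least $w^2/4-1$. The Leray spectral sequence with compact supports finishes the proof. ∎

Let $\Gamma\subset SU(2)$ be binary icosahedral or tetrahedral, of order $g$, with defining representation $Q$. For a representation $S$, put
$$h(S)=\frac1g\sum_{\gamma\ne1}\frac{\chi_Q(\gamma)}{2-\chi_Q(\gamma)}\bigl(\dim S-\chi_S(\gamma)\bigr).$$

**Lemma 3.2.** *Let $\rho=1^w\oplus R$, where $R$ contains neither $1$ nor $Q$. Put $r=\dim R$, $p=w+r$, and*
$$f(\rho)=h(\rho\otimes\bar\rho)+\frac{w^2}4-\frac{2pw}g.$$
*In the icosahedral case $f(\rho)\ge\frac7{30}p^2$. In the tetrahedral case $f(\rho)\ge p\left(\frac w6-\frac r{24}\right)$.*

*Proof.* Put $\eta(S)=\sum_{\gamma\ne1}(\dim S-\chi_S(\gamma))/(2-\chi_Q(\gamma))$. Then $\eta(1)=h(1)=0$. For nontrivial irreducible $S$, orthogonality of characters gives
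$$h(S)=\frac{2\eta(S)}g-\dim S,\qquad 2\eta(S)-\eta(Q\otimes S)=\dim S.$$
These equations determine $\eta$ from the McKay graph. Note also that $h(\rho\otimes\bar\rho)=2w\,h(R)+h(R\otimes\bar R)$.

*Icosahedral case.* The graph is the chain $1,Q,3,4,5,6,4',2'$, with $3'$ attached to $6$. We obtain:

| $S$ | $Q$ | $3$ | $4$ | $5$ | $6$ | $4'$ | $2'$ | $3'$ |
|---|---|---|---|---|---|---|---|---|
| $\eta$ | 119 | 236 | 350 | 460 | 565 | 380 | 191 | 284 |
| $60h$ | −1 | 56 | 110 | 160 | 205 | 140 | 71 | 104 |

Thus $h(S)\ge\frac{14}{45}\dim S$ for irreducible $S\ne1,Q$.

Let $S,S'$ be two such irreducibles, and put $N=\dim S\dim S'$. We claim that $h(S\otimes S')\ge\frac7{30}N$. This is clear unless the product contains $1$ or $Q$.

- If $S=S'$, the product contains $1$ once and no $Q$. Then $\frac{14}{45}(N-1)\ge\frac7{30}N$, because $N\ge4$.
- If $S,S'$ are adjacent, the product contains $Q$ once and no $1$. Then $\frac{14}{45}(N-2)-\frac1{60}\ge\frac7{30}N$ for $N\ge9$. The only remaining product is $2'\otimes4'=Q\oplus6$, for which $h=204/60$.

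All these representations are self-dual. Hence
$$f(\rho)\ge\tfrac{28}{45}wr+\tfrac7{30}r^2+\tfrac14w^2-\tfrac1{60}w(w+r)\ge\tfrac7{30}p^2.$$

*Tetrahedral case.* Let $\epsilon$ be a nontrivial character. The graph has three arms $\epsilon^j,\ Q\epsilon^j$, meeting at the representation $3$. On $Q,3,Q\epsilon^{\pm1},\epsilon^{\pm1}$, the values of $\eta$ are $23,44,31,16$, and those of $12h$ are $-1,8,7,4$.

So $h(R)\ge\frac29r$, and $h(S)\ge-\frac1{24}\dim S$ for every $S$. Therefore
$$f(\rho)\ge\tfrac16w^2+\tfrac{13}{36}wr-\tfrac1{24}r^2\ge p\left(\tfrac w6-\tfrac r{24}\right).\qquad∎$$

## 4. Moduli spaces

### 4.1 Setup

Let $X$ be as in Theorem B, with $n\ge1$. Put $m=0$ in cases (1) and (2). By connected sums and surgery on loops, we may assume that $X$ is connected and $b_1(X)=0$, without changing $b^+$.

Call the first $n$ boundary components $Y_1,\dots,Y_n$ *positive*, and the remaining $m$ *negative*. Fix a prime $p\ge7$ not dividing $|H_1(X;\mathbb Z)|$. Homology now has coefficients in $\mathbb F=\mathbb F_p$. Put
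$$\Delta=b^+(X)(p^2-1),\qquad W=X\#(T^2\times D^2).$$
The manifold $W$ has one more boundary component, $Y_0=T^2\times S^1$. Let $Y=\partial W$. Attach cylindrical ends, flat on $Y_0$ and round on the other components.

Use rank $p$ Hermitian bundles of degree one on $T^2$, trivial over $X$. Connections have a fixed determinant, which is trivial over $X$ and pulled back from $T^2$ on the end $Y_0$. Gauge transformations have determinant one. The terms *flat*, *instanton* and *charge* refer to the trace-free curvature $F$. The charge is $\kappa=\frac1{8\pi^2}\int\operatorname{tr}F^2$.

There is a unique flat connection $\tau$ on $T^2$. It is irreducible, and $H^*(T^2;\operatorname{ad}\tau)=0$. The flat connections on $Y_0$ are the $p$ twists of $\tau$ by central holonomy around $S^1$. All flat connections on $Y$ are nondegenerate.

The group $E=H^1(T^2;\mu_p)\cong(\mathbb Z/p)^2$ acts on connections over $W$ by tensoring with flat line bundles. For $\chi\in E$, there is an isomorphism $\chi\otimes\tau\cong\tau$, unique up to a scalar. Its action on the fibre $\mathbb C^p$ at a point $x_0\in T^2$ identifies $E$ with the clock-and-shift subgroup of $PU(p)$.

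The complexification of $\mathfrak g=\mathfrak{su}(p)$ is the sum of the nontrivial characters of $E$. So its Euler class $e$ is a nonzero polynomial in $x_1,x_2$ inside
$$H^*(E)=\textstyle\bigwedge[u_1,u_2]\otimes\mathbb F[x_1,x_2],\qquad x_i=\beta u_i .$$
Here $\beta$ is the Bockstein.

For $i\ge1$, choose disjoint properly embedded lines $\gamma_i$ from the end $Y_i$ to the end $Y_0$. On the ends they are product rays, and on $Y_0$ they lie over distinct points of $\{x_0\}\times S^1$. Choose the metric conformally flat near these lines, so that they are straight in local conformal charts.

### 4.2 Labels and cylinders

Let $\theta_i$ be the trivial connection for $i\ge1$, and let $\theta_0$ be the pullback of $\tau$.

A *label* on $Y_i$ is a pair $(\rho_i,\kappa_i)$. Here $\rho_i$ is a gauge class of flat connections, and $\kappa_i$ is the charge of some connection on $\mathbb R\times Y_i$ from $\theta_i$ to $\rho_i$. A label $a$ on $Y$ is a label on each component, and $\kappa(a)=\sum\kappa_i$. Write $\theta$ for the label with components $(\theta_i,0)$. Charges lie in $\frac1p\mathbb Z$ on $Y_0$, and in $\frac1{|\pi_1Y_i|}\mathbb Z$ otherwise.

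Define
$$O_a=\prod_{i\ge1}\bigl(\text{conjugacy class of }\rho_i\text{ in }\operatorname{Hom}(\pi_1Y_i,SU(p))\bigr).$$
This is a closed orientable homogeneous manifold on which $E$ acts. The manifold $O_\theta$ is a point.

Let $M(a,b)$ be the moduli space of instantons on $\mathbb R\times Y$ from $a$ to $b$, together with a frame at $-\infty$ over the base point of each $Y_i$, $i\ge1$. The charge on each component is the difference of the charges of the labels. There are $E$-equivariant maps
$$O_a\xleftarrow{\ s\ }M(a,b)\xrightarrow{\ t\ }O_b.$$

The map $s$ reads off the limits at $-\infty$ in the frames. To define the $i$th component of $t$, transport the limit at $+\infty$ backwards along the base line in $\mathbb R\times Y_i$ and read it in the frame. Then transport it forwards along the $i$th base line in $\mathbb R\times Y_0$. This last holonomy is a well-defined element of $PU(p)$.

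Changing the frames shows that $s$ and $t$ are fibre bundles. For $a\ne b$, put $\breve M(a,b)=M(a,b)/\mathbb R$, where all components are translated together.

These moduli spaces are regular without perturbation. On the spherical components this is the vanishing theorem on $S^4$ [AHS]. On the flat cylinder $\mathbb R\times Y_0$, the Weitzenböck formula makes a cokernel element parallel, hence zero.

An instanton on a spherical cylinder is a $\Gamma$-equivariant instanton on $\mathbb C^2\cup\infty$. The end $+\infty$ of the cylinder corresponds to the origin for a positive component, and to $\infty$ for a negative one. Let $\rho_0,\rho_\infty$ be the isotropy representations at these two points. The ADHM data consist of a representation $V$ and equivariant maps
$$B:V\to Q\otimes V,\qquad I:\rho_\infty\to V,\qquad J:V\to\rho_\infty.$$
One has
$$\rho_0=\rho_\infty+(Q-2)V,\qquad \kappa=\dim V/|\Gamma|. \tag{1}$$
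The moduli space framed at $\infty$ has dimension
$$4\langle V,\rho_\infty\rangle-2\langle V,(2-Q)V\rangle\in4\mathbb Z. \tag{2}$$

As index formulas, (1) and (2) hold for arbitrary equivariant connections, with $V$ the virtual Dirac index. Thus a label on a positive component is the same as a virtual representation $V$ for which $p+(Q-2)V$ is an actual representation.

Let $d(a)$ be the formal dimension of $M(\theta,a)$ minus $\dim O_a$. It is a sum over components, and adding one to a charge adds $4p$ to it. By additivity of the index, the fibres of $t:M(a,b)\to O_b$ have dimension $d(b)-d(a)$.

The component $Y_0$ contributes $4p\kappa_0$ to $d$. A positive component contributes
$$4p\kappa_i+h(\rho_i\otimes\bar\rho_i). \tag{3}$$
Indeed, for $\rho_\infty$ trivial, (1) turns (2) into
$$4p\kappa_i+\frac2g\sum_{\gamma\neq1}\frac{p^2-|\chi_{\rho_i}(\gamma)|^2}{2-\chi_Q(\gamma)},$$
and the conjugacy class has dimension $\frac1g\sum_\gamma(p^2-|\chi_{\rho_i}(\gamma)|^2)$.

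Write $a\le b$ if both of the following hold:

- On each positive component, $V(b)-V(a)$ is an actual representation.
- On each other component, either the labels agree or $a$ has smaller charge.

If $M(a,b)$ is nonempty, then $a\le b$.

### 4.3 Instantons on $W$

Perturb the equation on $W$ by the holonomy perturbations of [Kr, §3]. These are sums of terms obtained by multiplying holonomies by complex self-dual forms and projecting to $\mathfrak g$. They form a Banach space on which $E$ acts. They are bounded in $L^\infty$, uniformly in the connection, and Uhlenbeck limits of solutions solve the same equation.

Take the forms to be supported in a ball $\Omega$ away from the $\gamma_i$. Let the loops be dense in a compact region containing $W$ and a collar of each end.

Every solution is irreducible on that region, by unique continuation on the end $Y_0$. Hence an element of the cokernel of the universal linearisation vanishes on $\Omega$. It then solves the unperturbed adjoint equation, so it vanishes everywhere.

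Let $Z$ be a product of two odd-dimensional spheres with the standard free action of $E$. Their dimensions will be as large as needed. Choose a generic equivariant map from $Z$ to a small ball of perturbations.

Let $M(a)$ be the resulting parametrised moduli space, with limits $\rho_i$ and charge $\kappa(a)$. It is a smooth manifold, and it is empty if $\kappa(a)<0$. Transporting the limits along the $\gamma_i$ gives an equivariant map
$$\mathrm{ev}:M(a)\to Z\times O_a,\qquad \dim M(a)=\dim(Z\times O_a)+d(a)-\Delta .$$

To check the dimension, let $A_*$ be the flat connection that is trivial on $X$ and equals $\tau$ on $T^2\times D^2$. Mayer–Vietoris gives
$$H^1(W;\operatorname{ad}A_*)=0,\qquad H^+(W;\operatorname{ad}A_*)=H^+(X;\mathbb R)\otimes\mathfrak g. \tag{4}$$
This proves the formula for $a=\theta$, and index additivity gives the rest.

Fix an invariant triangulation of $Z$ transverse to all the maps $M(a)\to Z$.

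### 4.4 Holonomy and bubbling

Holonomy is discontinuous when a bubble forms on the path, so we must bound the size of the jump. Put
$$\mathcal J_k=\{u\in SU(p):\operatorname{rank}(u-1)\le2k\}.$$
These sets are closed and conjugation invariant, and $\mathcal J_k\mathcal J_l\subset\mathcal J_{k+l}$.

For $k\ge1$, the set $\mathcal J_k$ is a smooth image of a closed manifold of dimension at most
$$4pk-5. \tag{5}$$
If $2k\le p$, use the $SU(2k)$-bundle over the Grassmannian of $2k$-planes, which has dimension $4pk-4k^2-1$. Otherwise use $SU(p)$.

**Lemma 4.1.** *Suppose instantons $A_\nu$ on a Euclidean ball $B$ converge in the Uhlenbeck sense, losing charge $k$ at the centre and none elsewhere. After passing to a subsequence, their holonomies along a diameter $L$ converge to the holonomy of the limit multiplied by an element of $\mathcal J_k$.*

*Proof.* Let $\ell_\delta$ be the boundary of a half-disc of radius $\delta$, with the same centre as $B$ and with diameter on $L$. Up to conjugacy, the jump is the limit of the holonomy of $A_\nu$ around $\ell_\delta$, as first $\nu\to\infty$ and then $\delta\to0$. We induct on $k$.

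Fix a small $\varepsilon>0$. Shrink $B$ so that the limit connection has charge less than $\varepsilon/2$ on it. Among balls centred on $L$ whose complement in $B$ carries $A_\nu$-charge at most $\varepsilon$, choose one $B(x_\nu,r_\nu)$ of least radius. Then $x_\nu$ tends to the centre and $r_\nu\to0$.

Rescale this ball to unit size. A subsequence converges to an instanton of charge $k_0$ on $\mathbb R^4$, with bubbles of charges $k_j$, where $k_0+\sum k_j\le k$.

No bubble on $L$ has charge $k$. Otherwise a ball of radius $r_\nu/2$ around it would contradict minimality. So the inductive hypothesis applies to the bubbles on $L$.

By ADHM, an instanton of charge $k_0$ has a trivial summand of rank at least $p-2k_0$, so its holonomies lie in $\mathcal J_{k_0}$. Consequently, in the rescaled coordinates, the limiting holonomy around $\ell_R$ lies in $\mathcal J_k$ for all large $R$.

On the neck, the standard small-energy estimate [DK, §7.3] gives
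$$|F_{A_\nu}(x)|\le C\bigl(1+r_\nu^2|x-x_\nu|^{-4}\bigr).$$
The integral of this over the planar region between the rescaled $\ell_R$ and $\ell_\delta$ is $O(\delta^2+R^{-2})$. Thus the two holonomies are conjugate up to that error. Let $\delta\to0$ and $R\to\infty$. ∎

A *correspondence of rank $N$* from $O$ to $O'$ is a manifold with submersions to both, the second having fibres of dimension $N$. Ranks add under fibre products. Conjugating one factor of $O_a$ by elements of $\mathcal J_k$ defines a *jump correspondence* from $O_a$ to itself. By (5), its rank is at most $4pk-5$.

**Proposition 4.2.** *The spaces $\breve M(a,b)$ and $M(b)$ are the interiors of topological manifolds with boundaries*
$$\coprod_c\breve M(a,c)\times_{O_c}\breve M(c,b)\qquad\text{and}\qquad\coprod_aM(a)\times_{O_a}\breve M(a,b).$$
*The maps $(s,t)$ and $\mathrm{ev}$ extend continuously.*

*Consider a sequence leaving every compact subset of one of these manifolds with boundary. The limit points of its images lie in the images of finitely many fibre products of moduli spaces and jump correspondences. These have dimension at least two less than the original moduli space, and at least four less if bubbling occurs.*

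*The same holds over each open simplex of $Z$.*

*Proof.* By chain compactness, a subsequence converges to a broken instanton, possibly with bubbles.

Suppose there are no bubbles. Exponential decay on the necks shows that holonomies converge to the products of the holonomies of the pieces. All pieces are regular, and the gluing theorem gives a collar along the once-broken configurations. The gluing parameters are the isomorphisms between the flat limits, and these are exactly what the frames and the fibre products record. Each further break lowers the dimension by one.

Now suppose bubbles of total charge $k\ge1$ form. The total index of the pieces drops by $4pk$. Each bubble lies on at most one of the disjoint base lines. By Lemma 4.1 and conjugation invariance, its effect on the limiting evaluation is to insert a jump correspondence. By (5), the jumps restore at most $4pk-5$ dimensions. In the case of $\breve M(a,b)$, one more is restored if no nonconstant piece remains. The codimension is therefore at least four. ∎

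The extended map $t$ is still a fibre bundle, again by changing frames.

Orient the determinant lines on $W$, and orient those on cylinders compatibly with gluing. The group $E$ preserves these orientations because its order is odd.

Let $F_{ab}$ be the fibre of $t$ in $\breve M(a,b)$, and let $F_b$ be the formal fibre of $\mathrm{ev}$. Putting translation directions and outward normals first gives the usual signs:
$$\partial F_{ab}=\sum_c(-1)^{d(b)-d(c)}F_{cb}\times F_{ac},\qquad \partial F_b=\sum_aF_{ab}\times F_a. \tag{6}$$

## 5. A complex and a cocycle

### 5.1 Chains

We use chains that ignore sets of lower dimension. Here dimension means Hausdorff dimension, and negative dimension means empty. Hausdorff dimension bounds cohomological dimension, and piecewise smooth maps do not increase it. Write $H^{BM}_*$ for the dual of Čech cohomology with compact supports.

For a closed manifold or compact semialgebraic set $S$, put
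$$C_k(S)=\varinjlim H_k^{BM}(K\setminus L).$$
The limit is over compact pairs $L\subset K\subset S$ with $\dim K\le k$ and $\dim L\le k-1$. The connecting homomorphism defines $\partial$, and $\partial^2=0$.

A $k$-chain supported in dimension $k-1$ is zero. A smooth map from an oriented $k$-manifold defines a $k$-chain whenever its limit set at infinity has dimension at most $k-1$.

This complex computes $H_*(S)$. Indeed, a cycle is a class in $H^{BM}_k(K)$ for a compact $K$ of dimension at most $k$. It is a boundary exactly when it dies in a compact set of dimension at most $k+1$. Triangulate $S$. Successive radial projections push $K$ into the $k$-skeleton, through a homotopy whose track has dimension at most $k+1$. So the inclusion of simplicial chains is a quasi-isomorphism.

### 5.2 The complex

For $\xi\in C_k(O_b)$ and $a<b$, pull $\xi$ back along the bundle $t:\breve M(a,b)\to O_b$ and push it forward along $s$. By Proposition 4.2, this defines
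$$D_{ab}\xi=s_*t^!\xi\in C_{k+N}(O_a),\qquad N=d(b)-d(a)-1.$$

Once the boundary of $\breve M(a,b)$ is added, $s$ is proper on the support of $t^!\xi$ away from a subset of $O_a$ of dimension at most $k+N-2$. Such a set is invisible in $C_{k+N-1}$. So (6) gives
$$\partial D_{ab}\xi=D_{ab}\partial\xi+\sum_c(-1)^{k+d(b)-d(c)}D_{ac}D_{cb}\xi .$$

Call a set $\Lambda'$ of labels *convex* if $a\le c\le b$ with $a,b\in\Lambda'$ implies $c\in\Lambda'$. For a finite convex set we obtain a bounded complex of $\mathbb F[E]$-modules:
$$T[\Lambda']_j=\bigoplus_{b\in\Lambda'}C_{j-d(b)}(O_b),\qquad D\xi=\partial\xi+(-1)^k\sum_{a\in\Lambda',\,a<b}D_{ab}\xi .$$

Let $\Lambda$ be the set of labels satisfying both conditions below.

- On each positive component, the multiplicity $v_S$ in $V$ of every nontrivial irreducible $S$ is at most zero.
- On every other component, the label is $(\theta_i,0)$ or has negative charge.

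The set $\Lambda$ is closed downwards. On a positive component, the trivial representation has multiplicity $p-2v_1+v_Q\ge0$ in $\rho_i$. So on $\Lambda$ we have
$$v_1\le p/2,\qquad \kappa_i\le p/(2g). \tag{7}$$
In particular, only finitely many labels of $\Lambda$ have charge above any given bound. Put
$$T=T[\{a\in\Lambda:\kappa(a)\ge0\}].$$
The point $O_\theta$ is an invariant cycle, so it defines a chain map $\iota:\mathbb F\to T$.

### 5.3 The cocycle

Write $H_*(E;T)$ for group hyperhomology. In the degrees we use, it is computed by $C_*^{\rm simp}(Z)\otimes_ET$.

**Proposition 5.1.** *There is a linear map $\Psi:H_\Delta(E;T)\to\mathbb F$ such that $\Psi\circ\iota_*$ is evaluation of $\pm e^{b^+(X)}\in H^\Delta(E)$.*

*Proof.* *General position.* Start with the evaluation maps of the spaces $M(a)$ over open simplices of $Z$. Compose them with arbitrary finite sequences of correspondences $\breve M$ and jump correspondences. This gives a countable $E$-invariant family of smooth maps to each $O_b$.

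Call a compact subset of $O_b$ *$k$-generic* if it has dimension at most $k$ and misses every member of this family of codimension greater than $k$. Restrict to chains for which $K$ is $k$-generic and $L$ is $(k-1)$-generic. Since the family is closed under composition, Proposition 4.2 shows that these chains form a subcomplex of $T$.

The inclusion of this subcomplex is a quasi-isomorphism. It suffices to check this on each $O_b$. Repeat the argument of §5.1 with a triangulation transverse to the family. Replace the homotopy $H_z$, $0\le z\le1$, by $\exp(z(1-z)\alpha)H_z$, where $\alpha$ is a small element of the Lie algebra of the group acting transitively on $O_b$. By a dimension count, the track is $(k+1)$-generic for almost every $\alpha$.

*Definition of $\Psi$.* Let $\sigma$ be a simplex of $Z$ and $\xi$ a generic chain in $O_b$, of total degree $\Delta$. Define $\Psi(\sigma\otimes\xi)$ as the intersection number in $O_b$ of $\xi$ with $M(b)|_\sigma$. The dimensions are complementary, and each chain misses the boundary of the other, so this number is defined. It is $E$-invariant.

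Now take total degree $\Delta+1$. The chain $\xi$ misses the strata of $M(b)|_\sigma$ of codimension at least two. Its intersection number with the face $M(a)|_\sigma\times_{O_a}\breve M(a,b)$ equals that of $D_{ab}\xi$ with $M(a)|_\sigma$, since both are computed in $\breve M(a,b)$. Only labels $a\in\Lambda$ with $\kappa(a)\ge0$ occur. The boundary formula for intersection numbers and (6) therefore show that $\Psi$ is a cocycle.

*The value on $\theta$.* The space $M(\theta)$ is compact, because breaking or bubbling would leave negative charge on $W$. The class $\Psi\circ\iota_*$ is Poincaré dual to the map $M(\theta)/E\to Z/E$.

The unperturbed solutions of charge zero are flat. They correspond to homomorphisms $\pi_1X\to SU(p)$ that are trivial on the boundary, with $E$ acting by conjugation. A fixed homomorphism has image in the centre $\mu_p$, so it is trivial by the choice of $p$. Thus $A_*$ is the only fixed point.

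Choose a finite-dimensional invariant space $\Pi$ of perturbations that surjects onto the cokernels at all these flat connections. Over a small ball $\Pi_0\subset\Pi$, the solutions form an $E$-manifold $U$ with a proper equivariant map $q:U\to\Pi_0$. By cobordism invariance,
$$\Psi\circ\iota_*=\pm q_!(1)\in H_E^*(\Pi_0)=H^*(E).$$

By (4), there is an exact sequence of representations
$$0\to T_{A_*}U\to\Pi\to\mathfrak g^{\,b^+(X)}\to0.$$
Since $\mathfrak g^E=0$, the map $U^E\to\Pi_0^E$ is a diffeomorphism after shrinking $\Pi_0$.

Invert the Euler classes of the nontrivial characters of $E$. The localisation theorem [tD, III.3] then gives
$$q_!(1)=\pm\frac{e(\Pi/\Pi^E)}{e(T_{A_*}U/T_{A_*}U^E)}=\pm e^{b^+(X)} .$$
The inverted classes are not zero divisors, so this equality holds in $H^*(E)$. ∎

## 6. A vanishing theorem

The *level* of a label in $\Lambda$ is $-48$ times the sum of its charges on the negative components. It is a nonnegative integer, and $D$ does not decrease it. In this section all labels have level zero, so they equal $\theta$ on the negative components.

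Two such labels lie in the same *block* if they agree on $Y_0$ and, on each positive component, their classes $V$ differ by a multiple of the trivial representation.

By (1), adding $1$ to $V$ replaces two trivial summands of $\rho_i$ by $Q$. So within a block, the representations on $Y_i$ run through
$$1^{w_i-2j_i}\oplus Q^{j_i}\oplus R_i,\qquad 0\le j_i\le\lfloor w_i/2\rfloor,$$
where $R_i$ contains neither $1$ nor $Q$. The *bottom* of the block has every $j_i=0$, and its *top* has every $j_i$ maximal.

**Lemma 6.1.** *Let $\mathcal B$ be a block with bottom $a$. Then $H_j(T[\mathcal B])=0$ for*
$$j<d(a)+\sum_{i=1}^n\left(\frac{w_i^2}4-1\right).$$

*Proof.* Consider an instanton from $a$ to a label $b\in\mathcal B$, on one positive component. Its ADHM representation is $1^{j_i}$. Equivariance forces $B=0$, and forces $I,J$ to factor through the invariant subspace $\mathbb C^{w_i}$. The ADHM conditions become
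$$IJ=0,\qquad II^*=J^*J>0.$$
Modulo $U(j_i)$, such data are classified by $JI$, which is an arbitrary square-zero endomorphism of rank $j_i$.

Write its singular value decomposition as $JI=\sum_l\lambda_l^2\,e_l\otimes f_l^*$. The vectors $e_l,f_l$ are jointly orthonormal. The instanton is the direct sum of a flat connection and standard $SU(2)$ instantons centred at the origin, of scales $\lambda_l$, in the planes $\langle e_l,f_l\rangle$.

Its image under $t$ is the representation in which each of these planes, with its given basis, has become $Q$. Since $Q$ is irreducible and does not occur in $R_i$, this representation records exactly two things: the value of $s$, and the partial isometry $\sum e_l\otimes f_l^*$. So the fibre of $t$ is the cone of positive Hermitian $j_i\times j_i$ matrices.

Let $\mathcal N\to O_a$ be the bundle of tuples of square-zero endomorphisms of the invariant subspaces. Its fibre is $\prod_i\mathcal N_{w_i}$. We have identified the spaces $M(a,b)$, for $b\in\mathcal B$, with the rank strata of $\mathcal N$. Each stratum is a bundle of open cells over $O_b$. Define
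$$\Phi:T[\mathcal B]_j\to C_{j-d(a)}(\mathcal N\cup\infty)/C_{j-d(a)}(\infty),\qquad \Phi(\xi)=t^!\xi .$$

There is no bubbling on the cylinder in these explicit families. If a scale tends to infinity, the point of $\mathcal N$ tends to $\infty$. If the scales stay bounded and some tend to zero, the instanton breaks at the positive end. The limit in $\mathcal N$ is then the point given by the remaining summands.

Hence the inclusion $M(a,b)\to\mathcal N$ extends over each face $M(a,c)\times_{O_c}\breve M(c,b)$, by projection to the first factor. Multiple breaks have codimension at least two. The second formula in (6), with the cylinder in place of $W$, gives $\partial\Phi=\Phi D$.

Filter both sides by the total rank $\sum j_i$. On the graded pieces, $\Phi$ induces the Thom isomorphisms of the cell bundles. Therefore
$$H_j(T[\mathcal B])\cong H^{BM}_{j-d(a)}(\mathcal N).$$
Now apply Lemma 3.1, the Künneth theorem, and the Leray spectral sequence over $O_a$. ∎

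Let $T_0$ be the level-zero quotient of $T$. Put $c=7/30$ if the positive components are icosahedral, and $c=7/72$ if they are tetrahedral.

**Proposition 6.2.** *The map $H_j(E)\to H_j(E;T_0)$ induced by $\iota$ is zero for $j<cnp^2-n$.*

*Proof.* On a positive component, the top of a block has charge
$$\frac1g\Bigl(\Bigl\lfloor\frac{p+v_Q}2\Bigr\rfloor+\sum_{S\ne1}v_S\dim S\Bigr).$$
This is strictly increasing in each $v_S$. So if $a<b$ lie in different blocks, the block of $a$ has smaller top charge.

Let $\widehat T$ be the complex on the union of all blocks whose top has nonnegative charge. This is a finite convex set of labels, and $T_0$ is a quotient of $\widehat T$.

The point $O_\theta$ is a cycle in $\widehat T$ too. Indeed, suppose $a<\theta$ has level zero and $M(a,\theta)$ is nonempty. By (2) and the index on $Y_0$, the fibres of $s:M(a,\theta)\to O_a$ have dimension a positive multiple of four. Thus $\dim\breve M(a,\theta)>\dim O_a$, and the chain $D_{a\theta}[O_\theta]$ is zero.

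So $\mathbb F\to T_0$ factors through $\widehat T$. It suffices to prove that $H_j(\widehat T)=0$ for $j<cnp^2-n$, since the same vanishing then holds for hyperhomology. Filtering by top charge reduces this to a single block.

Let that block have bottom $a$ and top $b$. Then $\kappa(a)\ge\kappa(b)-\sum w_i/(2g)$ and $\kappa(b)\ge0$. By (3) and Lemma 6.1, its homology vanishes in degrees below
$$\sum_{i=1}^nf(1^{w_i}\oplus R_i)-n .$$
In the icosahedral case, Lemma 3.2 finishes the proof.

In the tetrahedral case, put $r_i=\dim R_i$. The multiplicities of $1$ and $Q$ in $\rho_i$ are $p-2v_1+v_Q$ and $v_1-2v_Q+v_3$. Hence
$$r_i=3v_Q-2v_3\le-2v_3 .$$
Together with (7), this gives $\dim V\le v_1+3v_3\le(p-3r_i)/2$ throughout the block. Since $\kappa(b)\ge0$ and $\kappa_0\le0$, we get $\sum r_i\le np/3$. Lemma 3.2 now yields
$$\sum_if(1^{w_i}\oplus R_i)\ge p\Bigl(\frac{np}6-\frac5{24}\sum_ir_i\Bigr)\ge\frac7{72}np^2.\qquad∎$$

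*Proof of Theorem B(1) and B(2).* Here $T=T_0$. Since $e^{b^+(X)}\ne0$, Proposition 5.1 shows that $\iota_*$ is nonzero in degree $\Delta$. By Proposition 6.2,
$$b^+(X)(p^2-1)\ge cnp^2-n.$$
This holds for all sufficiently large primes $p$, so $b^+(X)\ge cn$. ∎

## 7. Boundary components of both orientations

We now prove Theorem B(3). By (7), the positive components carry total charge at most $np/240$. So all labels of $T$ have level at most $np/5$, independently of $m$. We will show that each positive level costs only about $p$ in degree.

Let $T^\circ\subset T$ be obtained by omitting the labels of positive level whose representations on the negative components are all trivial.

**Lemma 7.1.** *$T^\circ$ is a subcomplex.*

*Proof.* Let $b$ be retained and $a$ omitted. An instanton from $a$ to $b$ is nonconstant on some negative component.

Suppose it is also nonconstant on another component. Relative translation of the two preserves $s$ and $t$. So $D_{ab}\xi$ is supported in lower dimension, and vanishes.

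Otherwise, $s$ is the composite of $t$ with the projection to the positive factors. By (2), the fibres of $t$ on $\breve M(a,b)$ have dimension at least three. Again $D_{ab}\xi=0$. ∎

Let $T'$ be the kernel of $T^\circ\to T_0$. It is filtered by level, with at most $np/5$ steps. Each graded piece is a direct sum of complexes $T_\lambda$. Here $\lambda$ is a fixed label on the negative components, and at least one of its representations is nontrivial.

Let $\mathbb P=\bigcup_l\mathbb P(\mathbb C^p\otimes\mathbb C^l)$, with $E$ acting through $PU(p)$. Let $C_*(\mathbb P)$ denote its smooth singular chains.

**Lemma 7.2.** *The augmentation $C_*(\mathbb P)\otimes T_\lambda\to T_\lambda$ has a section in the derived category of $\mathbb F[E]$-modules.*

*Proof.* Let $O_\lambda$ be the product of the conjugacy classes on the negative components. Choose a negative component $Y_i$ with $\rho_i$ nontrivial.

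*A line bundle.* The representation $\rho_i$ has trivial determinant and prime dimension $p\ge7$, so it is not isotypic. One isotypic summand defines a $U(p)$-equivariant vector bundle on $O_\lambda$ of rank prime to $p$. Combining powers of its determinant and of $\det\mathbb C^p$ gives an equivariant line bundle $\mathcal L$ on which the centre of $U(p)$ acts with weight one.

*Lifting the holonomy.* We lift the holonomy along the $i$th base line in $\mathbb R\times Y_0$ from $PU(p)$ to $U(p)$. Restrict the instanton to the copy of $\mathbb R\times T^2$ containing that line. Choose a gauge in which it converges exponentially to $\tau$ at both ends. In this gauge it has a holonomy $u\in SU(p)$, and a Chern–Simons invariant $\mathrm{cs}\in\mathbb R/\mathbb Z$ relative to $\tau$.

Two such gauges differ by a transformation with central limits, whose ratio is $\exp(2\pi\sqrt{-1}\,j/p)$ for some $j$. This multiplies $u$ by the same scalar. It changes $\mathrm{cs}$ by the charge of a $PU(p)$-bundle on $T^2\times T^2$ with degrees $1$ and $j$ on the factors. That charge is
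$$c_2-\tfrac{p-1}{2p}c_1^2\equiv\pm j/p\pmod{\mathbb Z},$$
with a universal sign.

So $\tilde u=\exp(\mp2\pi\sqrt{-1}\,\mathrm{cs})\,u$ is well defined. It is multiplicative under breaking, and $E$ acts on it by conjugation.

*The section.* Let $S_l\to O_\lambda$ be the unit sphere bundle of $\mathcal L^{-1}\otimes\mathbb C^p\otimes\mathbb C^l$. The group $E$ acts diagonally on $S_l$, because the central weights cancel. Let the holonomies from $Y_0$ act only on $O_\lambda$ and $\mathcal L$, using $\tilde u$ in the $i$th factor. The maps
$$S_l\longrightarrow\mathbb P(\mathbb C^p\otimes\mathbb C^l)\times O_\lambda\longrightarrow O_\lambda$$
are $E$-equivariant. They commute with these holonomies, which act trivially on the projective space.

In $T_\lambda$, instantons are constant on the negative components. They act on the factor $O_\lambda$ only through the holonomies from $Y_0$. We can therefore replace that factor by either of the other two spaces, and define complexes by the same formulas.

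The proof that $D^2=0$ still applies. At a bubble the phase of $\tilde u$ adds one parameter, and bubbling had codimension at least four.

Let $l\to\infty$. Filtering by labels, the Künneth theorem identifies the middle complex with $C_*(\mathbb P)\otimes T_\lambda$ up to quasi-isomorphism. The composite map is a quasi-isomorphism because $S^\infty$ is contractible. This gives the section. ∎

Let $\mathcal P^1$ be the first Steenrod power, and put
$$y=\beta\mathcal P^1\beta(u_1u_2)=x_1^px_2-x_1x_2^p\in H^{2p+2}(E).$$
The next proof uses the category-weight argument of Fadell and Husseini [FH].

**Lemma 7.3.** *For $q=\lceil np/10\rceil$, the class $y^q$ annihilates $H_*(E;T')$.*

*Proof.* Work in the derived category. Let $\phi:\mathbb F\to\mathcal C$ be the map to the cone of the augmentation $C_*(\mathbb P)\to\mathbb F$. By Lemma 7.2, $\phi\otimes1$ vanishes on each graded piece of $T'$.

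Suppose $M'\to M\to M''$ is an exact triangle and $\phi\otimes1_{M''}=0$. Then $\phi\otimes1_M$ factors through $\mathcal C\otimes M'$. Since $T'$ has at most $2q$ levels, induction gives
$$\phi^{\otimes2q}\otimes1_{T'}=0 .$$
It remains to show that $y:\mathbb F\to\mathbb F[2p+2]$ factors through $\phi^{\otimes2}$. Equivalently, $y$ must vanish in the equivariant cohomology of the join $\mathbb P*\mathbb P$.

The integral Bockstein $z$ of $u_1u_2$ generates $H^3(E;\mathbb Z)\cong\mathbb Z/p$. In the Borel fibration of $\mathbb P$, the generator of $H^2(\mathbb P;\mathbb Z)$ transgresses to the obstruction to linearising $E\subset PU(p)$. This obstruction is nonzero, so $z$ vanishes in $H^3_E(\mathbb P;\mathbb Z)$.

By Mayer–Vietoris, on $\mathbb P*\mathbb P$ we therefore have $z=\delta\alpha$ for some $\alpha\in H^2_E(\mathbb P\times\mathbb P;\mathbb Z)$. Reducing modulo $p$ gives
$$y=\beta\mathcal P^1\delta\alpha=\pm\delta\beta(\alpha^p)=0.\qquad∎$$

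*Proof of Theorem B(3).* Put $j=\Delta+(2p+2)q$, and suppose that $j<\frac7{30}np^2-n$.

Let $\zeta\in H_j(E)$. By Proposition 6.2, its image in $H_j(E;T^\circ)$ comes from $H_j(E;T')$. By Lemma 7.3, that image is killed by $y^q$. Proposition 5.1 then gives
$$\langle e^{b^+(X)}y^q,\zeta\rangle=\pm\Psi\bigl(y^q\cap\iota_*\zeta\bigr)=0 .$$
This holds for every $\zeta$. But $e^{b^+(X)}y^q$ is a nonzero polynomial in $x_1,x_2$, which is a contradiction. Hence
$$b^+(X)(p^2-1)+(2p+2)\Bigl\lceil\frac{np}{10}\Bigr\rceil\ge\frac7{30}np^2-n .$$
Divide by $p^2$ and let $p\to\infty$. This gives
$$b^+(X)\ge\frac{7n}{30}-\frac n5=\frac n{30}.\qquad∎$$
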